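\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\bs}{\mathbf s}
\newcommand{\bi}{\mathbf i}
\newcommand{\bU}{\mathbf U}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\SSp}{SS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\title{The tangent spaces of Schubert varieties in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a combinatorial rule for the Zariski tangent space of every Schubert variety at every point, for every semisimple group in characteristic zero. In simply laced type, an inversion $\beta$ of $x$ is a weight of $T_xX^w$ if and only if, for every way of writing $\beta$ as a sum of inversions, deleting the corresponding letters from a reduced word for $x$ leaves a word containing $w$. In particular, the equivariant $K$-class determines the tangent space. In the other types the same rule is applied to the unfolded word. The main step is to show that the characteristic cycle of a root vector contains every component of Lusztig's nilpotent variety.
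\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected semisimple complex group, with opposite Borel subgroups $B,B^-$, maximal torus $T=B\cap B^-$, roots $\Phi=\Phi^+\sqcup\Phi^-$ and Weyl group $W$. Let $X^w=\overline{B^-wB/B}\subset G/B$. Every point of $X^w$ is a $B^-$-translate of a point $xB$ with $x\ge w$. We determine the tangent spaces $T_xX^w$ at these points.

The weights of $T_x(G/B)$ are the roots in $x\Phi^-$, each with multiplicity one. So $T_xX^w$ is determined by its weights. The negative roots in $x\Phi^-$ always occur, because they are tangent to $B^-xB/B$. Fix a reduced word $\bs=(s_{i_1},\dots,s_{i_l})$ for $x$. The remaining candidates are the \emph{inversions}
\[
\gamma_j=s_{i_1}\cdots s_{i_{j-1}}(\alpha_{i_j}),\qquad j\in[l]=\{1,\dots,l\}.
\]
For $F\subset[l]$, let $\bs\setminus F$ be the word obtained by deleting the letters in the positions $F$. A word \emph{contains} $w$ if some subword is a reduced word for $w$. Equivalently, its Demazure product is $\ge w$ \cite[Lemma 3.4]{KM}.

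\subsection*{Previous results}
By Carrell and Peterson \cite{Car}, $\gamma_j$ is the tangent weight of a $T$-stable curve in $X^w$ if and only if $s_{\gamma_j}x\ge w$. Lakshmibai and Seshadri \cite{LS} determined the tangent spaces in type $A$, where they are spanned by such curves. This fails in other types. Lakshmibai \cite{Lak} found separate, much more complicated formulas in types $B$, $C$ and $D$; see \cite[Chapter 5]{BL}. Polo \cite{Polo} gave a criterion valid in all types, which translates the problem into deciding whether certain vectors lie in Demazure modules.

Graham and Kreiman \cite{GK1} sought a type-independent combinatorial rule. They proved that if $\gamma_j$ is not a sum of other inversions, then it is a tangent weight if and only if $\bs\setminus\{j\}$ contains $w$. This settles the cominuscule case. In \cite{GK2} they showed that all tangent weights lie in the cone spanned by the curve weights. To our knowledge, no combinatorial rule for the whole tangent space was known in types $E_6$, $E_7$, $E_8$ and $F_4$, and no type-independent one was known even for the classical groups.

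\subsection*{New results}
A \emph{decomposition} of $\gamma_j$ is an equality $\gamma_j=\sum_{k\in F}n_k\gamma_k$ with positive integers $n_k$. The trivial decomposition, with $F=\{j\}$, is allowed. Let $Y_x^w=X^w\cap BxB/B$ be the Kazhdan--Lusztig variety. Let $[\mathcal O_{X^w}]|_x\in R(T)$ be the restriction to $xB$ of the equivariant $K$-class of $X^w$.

\begin{mainthm}\label{A}
Let $G$ be simply laced, $w\le x$ and $j\in[l]$. The following are equivalent.
\begin{enumerate}
\item $\gamma_j$ is a weight of $T_xX^w$.
\item No nonzero regular function of weight $-\gamma_j$ on $BxB/B$ vanishes on $Y_x^w$.
\item For every decomposition $\gamma_j=\sum_{k\in F}n_k\gamma_k$, the word $\bs\setminus F$ contains $w$.
\item $[\mathcal O_{X^w}]|_x$ has no term $e^{-\nu}$ with $\nu\ne0$ and $\gamma_j-\nu\in\sum_k\mathbb Z_{\ge0}\gamma_k$.
\end{enumerate}
\end{mainthm}

When $\gamma_j$ has only the trivial decomposition, (3) is the criterion of Graham and Kreiman.

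An arbitrary $G$ is the fixed group of a pinned automorphism $\sigma$ of a simply laced group $\widetilde G$, such that no two nodes in one $\sigma$-orbit are adjacent. Types $C_n,B_n,F_4,G_2$ come from $A_{2n-1},D_{n+1},E_6,D_4$ respectively. We have $W=\widetilde W^\sigma$, and each simple reflection of $W$ is the product of the commuting simple reflections of $\widetilde W$ in one orbit. Replacing each letter of $\bs$ by this \emph{block} of letters gives a reduced word $\tilde\bs$ for $x$ in $\widetilde W$, the \emph{unfolding} of $\bs$.

\begin{mainthm}\label{B}
Let $G$ be arbitrary and $w\le x$. Let $\tilde\gamma$ be the inversion at any position in the $j$-th block of $\tilde\bs$. Then $\gamma_j$ is a weight of $T_xX^w$ if and only if $\tilde\gamma$ is a weight of $T_x\widetilde X^w$, that is, if and only if condition {\rm(3)} holds for $\tilde\gamma$, $\tilde\bs$ and $w$.
\end{mainthm}

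Unfolding cannot be omitted (Example \ref{C4}). Theorems \ref{A} and \ref{B} also give the tangent spaces of the varieties $\overline{BwB/B}=w_0X^{w_0w}$, and those of Schubert varieties in $G/P$, by pulling back along the smooth map $G/B\to G/P$. These varieties are defined over $\mathbb Q$, so the rule holds over any field of characteristic zero. We make no claim in positive characteristic.

The essential implication is (1)$\Rightarrow$(2): if there is any equation of weight $-\gamma_j$, then there is one with a linear term. It follows from a property of Demazure modules. Let $\fn,\fn^-$ be the nilradicals of the Lie algebras of $B,B^-$, with root vectors $e_\beta,f_\beta$ for $\beta\in\Phi^+$. Let $V(\lambda)$ be the simple module of dominant highest weight $\lambda$, with extremal vectors $v_{x\lambda}$. Put $V_w(\lambda)=U(\fn)v_{w\lambda}$.

\begin{mainthm}\label{C}
Let $G$ be simply laced, $x,w\in W$ and $\beta\in\Phi^+$. If $f_\beta v_{x\lambda}\in V_w(\lambda)$, then $uv_{x\lambda}\in V_w(\lambda)$ for every $u\in U(\fn^-)$ of weight $-\beta$.
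\end{mainthm}

To prove this we use the basis of $U(\fn^-)$ defined by characteristic cycles. It is compatible with Demazure modules (Section \ref{sCC}), and $f_\beta$ involves \emph{every} basis vector of its weight (Section \ref{sroot}). Theorems \ref{C} and \ref{A} are deduced in Section \ref{sproof}, and Theorem \ref{B} is proved in Section \ref{sfold}.

\section{The ideal of a Kazhdan--Lusztig variety}\label{sKL}

In this section $G$ is arbitrary. Let $C_x=BxB/B$ and $\Omega_x=xB^-B/B$, and let $U^-$ be the unipotent radical of $B^-$. The action map is a $T$-equivariant isomorphism
\begin{equation}\label{chart}
(U^-\cap xU^-x^{-1})\times C_x\ \xrightarrow{\ \sim\ }\ \Omega_x .
\end{equation}
The first factor preserves $B^-$-orbits. So \eqref{chart} identifies $X^w\cap\Omega_x$ with the product of that factor and $Y_x^w$, and $B^-wB/B\cap C_x$ is dense in $Y^w_x$.

Let $u_i(z)$ and $\dot s_i$ be the images of $\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in the $i$-th root $\mathrm{SL}_2$. The map
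\begin{equation}\label{coords}
(z_1,\dots,z_l)\longmapsto u_{i_1}(z_1)\dot s_{i_1}\cdots u_{i_l}(z_l)\dot s_{i_l}B
\end{equation}
is an isomorphism $\C^l\to C_x$. The function $z_k$ has weight $-\gamma_k$. Grade $R=\C[z_1,\dots,z_l]$ by $\deg z_k=\gamma_k$, and let $I\subset R$ be the ideal of $Y_x^w$. Then $\gamma_j$ is a weight of $T_xX^w$ if and only if no element of $I_{\gamma_j}$ has a nonzero linear term. Condition (2) says that $I_{\gamma_j}=0$.

Call $F\subset[l]$ a \emph{face} if $\bs\setminus F$ contains $w$. The faces form the subword complex of \cite{KM}. A \emph{face monomial} is a monomial $\prod z_k^{n_k}$ whose support $\{k:n_k>0\}$ is a face. Put $K=[\mathcal O_{X^w}]|_x$, so that
\begin{equation}\label{char}
\sum_\nu\dim(R/I)_\nu\,e^{-\nu}=\frac{K}{\prod_k(1-e^{-\gamma_k})}.
\end{equation}
The following lemma is known.

\begin{lemma}\label{hilb}
The dimension of $(R/I)_\nu$ is the number of face monomials of degree $\nu$.
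\end{lemma}

\begin{proof}
The formula of Graham and Willems (\cite{Wil}, \cite[\S5.3]{GK1}) states that
\[
K=\sum_t(-1)^{|t|-\ell(w)}\prod_{k\in t}(1-e^{-\gamma_k}),
\]
where $t\subset[l]$ runs over the subwords of $\bs$ with Demazure product $w$. Substitute this in \eqref{char} and expand. A monomial with support $F$ is counted with coefficient $\sum_{t\cap F=\emptyset}(-1)^{|t|-\ell(w)}$. This sum is empty if $F$ is not a face. If $F$ is a face, it equals $1$ by \cite[Theorem 3.7]{KM}; see \cite[\S4.3]{GK1}.
\end{proof}

\begin{proposition}\label{easy}
For any $G$, conditions {\rm(2)}, {\rm(3)} and {\rm(4)} are equivalent, and they imply {\rm(1)}.
\end{proposition}

\begin{proof}
Clearly (2) implies (1). By Lemma \ref{hilb}, $I_{\gamma_j}=0$ if and only if every monomial of degree $\gamma_j$ is a face monomial. This is (3).

Write $\nu\preceq\nu'$ if $\nu'-\nu\in\sum_k\mathbb Z_{\ge0}\gamma_k$. By \eqref{char}, $K$ has constant term $1$, and
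\[
1-K=\prod_k(1-e^{-\gamma_k})\cdot\sum_\nu\dim I_\nu\,e^{-\nu}.
\]
If $I_{\gamma_j}=0$, then $I_\nu=0$ for all $\nu\preceq\gamma_j$, since $R$ is a domain. So $1-K$ has no term $e^{-\nu}$ with $\nu\preceq\gamma_j$, which is (4). Conversely, (4) implies that $e^{-\gamma_j}$ does not occur in $(1-K)/\prod_k(1-e^{-\gamma_k})$, which is (2).
\end{proof}

\section{Characteristic cycles and Demazure modules}\label{sCC}

In Sections \ref{sCC}--\ref{sproof}, $G$ is simply laced. This section uses the methods of Lusztig \cite{Lus} and Kashiwara--Saito \cite{KSa}; see also \cite{Hen}. For Nakajima quiver varieties, analogous descriptions of Demazure modules are due to Savage and Tingley \cite{Sav,ST}.

\subsection{Characteristic cycles}
A constructible function $\varphi:E\to\C$ on a smooth variety has a characteristic cycle $\CC(\varphi)$. This is a linear combination of irreducible conic Lagrangian subvarieties of $T^*E$, and it depends linearly on $\varphi$. Write $\SSp(\varphi)$ for its support. Call $\varphi$ \emph{definite} if $\CC(\varphi)$ is a nonzero scalar multiple of an effective cycle. We use three standard facts. For the first two, see \cite[Chapter IX]{KS} and \cite{Gin}, or the summary in \cite[\S2]{Hen}. The third is \cite[Theorem 3.2]{Gin}.

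\begin{itemize}
\item[(C1)] $\CC$ commutes with restriction to open sets and with external products, and $\CC(1_E)$ is $(-1)^{\dim E}$ times the zero section.
\item[(C2)] Let $p:X\to E$ be a proper map of smooth varieties, with associated maps
\[
T^*X\xleftarrow{\ p_d\ }X\times_ET^*E\xrightarrow{\ p_\pi\ }T^*E .
\]
Then $\CC(p_*\psi)=\pm\,p_{\pi*}\,p_d^!\,\CC(\psi)$. Here $p_*$ is integration along the fibres with respect to the Euler characteristic, and $p_d^!$ is the refined pullback.
\item[(C3)] Let $E$ be irreducible and let $h\neq0$ be a regular function on $E$. Let $\mathcal X\subset T^*E\times\C$ be the closure of
\[
\{(y,\ t\,dh(y)/h(y),\ t):h(y)\ne0,\ t\ne0\}.
\]
Then $\CC(1_{\{h\ne0\}})$ is $(-1)^{\dim E}$ times the divisor of $t$ on $\mathcal X$. In particular, $1_{\{h\neq0\}}$ is definite and $\SSp(1_{\{h\neq0\}})=\mathcal X\cap\{t=0\}$.
\end{itemize}

\subsection{Quivers}
Orient the Dynkin diagram to obtain a quiver $Q$. Identify dimension vectors with sums $\nu=\sum\nu_i\alpha_i$. Let $E_\nu$ be the space of representations of $Q$ on a fixed graded vector space of dimension $\nu$. The group $\GL_\nu=\prod_i\GL_{\nu_i}$ acts on it. By Gabriel's theorem there are finitely many orbits. For a positive root $\beta$, the indecomposable representations form a single open orbit $O_\beta\subset E_\beta$, and their only endomorphisms are scalars.

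The invariant functions on the spaces $E_\nu$ form an algebra. For $\varphi'$ on $E_{\nu'}$ and $\varphi''$ on $E_{\nu''}$, the product is
\[
(\varphi'\varphi'')(M)=\int_{N\subset M}\varphi'(M/N)\,\varphi''(N)\,d\chi,
\]
where $N$ runs over the subrepresentations of dimension $\nu''$. By work of Ringel, Schofield and Riedtmann (see \cite{Rie} and \cite[\S10]{Lus}), this algebra is isomorphic to $\bU=U(\fn^-)$. The Chevalley generator $f_i$ corresponds to the function $1$ on the point $E_{\alpha_i}$, and $f_\beta$ corresponds to a nonzero multiple of $1_{O_\beta}$. We identify the two algebras and write $\bU_\nu$ for the part of weight $-\nu$.

A point $(y,\eta)$ of $T^*E_\nu=E_\nu\times E_\nu^*$ is a representation of the doubled quiver. The moment map is given by $\langle\mu(y,\eta),\xi\rangle=\eta(\xi\cdot y)$ for $\xi\in\operatorname{Lie}\GL_\nu$. Its zero set $\Lambda_\nu$ is Lusztig's nilpotent variety. Its points are the modules of dimension $\nu$ over the preprojective algebra, which we simply call \emph{modules}. Let $S_i$ be the simple module of dimension $\alpha_i$. We identify invariant subsets of $\Lambda_\nu$ with sets of isomorphism classes of modules.

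The variety $\Lambda_\nu$ is the union of the conormal bundles to the orbits in $E_\nu$. Their closures are its irreducible components, and they all have dimension $\dim E_\nu$. For an orbit $O$, the cycle $\CC(1_O)$ is $\pm[\overline{T^*_OE_\nu}]$ plus a combination of the components belonging to smaller orbits. Hence $\bU_\nu$ has a basis $\{b_Z\}$, indexed by the components $Z$ of $\Lambda_\nu$, with
\[
\CC(b_Z)=[Z].
\]

\begin{lemma}\label{prod}
Let $\varphi'\in\bU_{\nu'}$, $\varphi''\in\bU_{\nu''}$ and $\nu=\nu'+\nu''$. For $M\in\Lambda_\nu$, let $\mathcal S(M)$ be the set of submodules $N\subset M$ with $N\in\SSp(\varphi'')$ and $M/N\in\SSp(\varphi')$.
\begin{enumerate}
\item[(a)] If $M\in\SSp(\varphi'\varphi'')$, then $\mathcal S(M)\ne\emptyset$.
\item[(b)] If $\varphi',\varphi''$ are definite and $\mathcal S(M)$ has exactly one element, then $M\in\SSp(\varphi'\varphi'')$.
\end{enumerate}
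\end{lemma}

\begin{proof}
Let $V$ be the underlying graded space. Let $X$ be the smooth variety of pairs $(y,N)$, where $y\in E_\nu$ and $N\subset V$ is a $y$-stable graded subspace of dimension $\nu''$. The projection $p:X\to E_\nu$ is proper, and $\varphi'\varphi''=p_*\psi$ for $\psi(y,N)=\varphi'(y|_{V/N})\varphi''(y|_N)$.

We first compute $\Sigma=p_d^{-1}(\SSp(\psi))$. Fix $N$, and let $E(N)\subset E_\nu$ be the subspace of representations preserving $N$. Let $U_N$ be the unipotent radical of a parabolic subgroup opposite to the stabilizer of $N$. Then $(g,y)\mapsto(g\cdot y,gN)$ is an open embedding $U_N\times E(N)\to X$. On this chart, $\psi$ is the pullback of $\varphi'\boxtimes\varphi''$ along the linear surjection $r:E(N)\to E_{\nu'}\times E_{\nu''}$.

By (C1), a covector $p^*\eta$ at $(y,N)$ therefore lies in $\SSp(\psi)$ if and only if:
\begin{itemize}
\item $\eta|_{E(N)}$ is the pullback under $r$ of a covector in $\SSp(\varphi')\times\SSp(\varphi'')$ at $r(y)$; and
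\item $\eta(\xi\cdot y)=0$ for all $\xi\in\operatorname{Lie}U_N$.
\end{itemize}
The first condition says that the reversed arrows $\eta$ preserve $N$, and that the representations induced on $V/N$ and $N$ lie in $\SSp(\varphi')$ and $\SSp(\varphi'')$. In that case $\mu(y,\eta)$, regarded as a graded endomorphism of $V$, lies in $\bigoplus_i\Hom(V_i/N_i,N_i)$. This space is dual to $\operatorname{Lie}U_N$, so the second condition says that $\mu(y,\eta)=0$. Thus
\[
\Sigma=\{(M,N):M\in\Lambda_\nu,\ N\in\mathcal S(M)\}.
\]
By (C2), $\SSp(\varphi'\varphi'')\subset p_\pi(\Sigma)$. This proves (a).

Under the hypotheses of (b), the same charts show that $\psi$ is definite. The proper map $p_\pi:\Sigma\to T^*E_\nu$ has a one-point fibre over $M$. So it is finite over an open neighbourhood of $M$, and we restrict to that neighbourhood. Since $p_\pi(\Sigma)\subset\Lambda_\nu$, we now have $\dim\Sigma\le\dim E_\nu$.

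For each component $L$ of $\SSp(\psi)$, the expected dimension of $p_d^{-1}(L)$ is $\dim E_\nu$. As $p_d$ is a map of smooth varieties, every component of $p_d^{-1}(L)$ has exactly this dimension and occurs in $p_d^![L]$ with positive multiplicity \cite[\S\S7.1, 8.2]{Ful}. So $p_d^!\CC(\psi)$ is a nonzero multiple of an effective cycle with support $\Sigma$. Its pushforward under a finite map has support $p_\pi(\Sigma)$, which contains $M$.
\end{proof}

\subsection{Subspaces defined by support conditions}
Put $\varepsilon_i(M)=\dim\Hom(M,S_i)$ and $\varepsilon_i^*(M)=\dim\Hom(S_i,M)$. For a component $Z$, let $\varepsilon_i(Z)$ and $\varepsilon_i^*(Z)$ be the generic values, which are also the minimum values.

For a sequence $\bi=(i_1,\dots,i_m)$ of nodes, let $\bU(\bi)$ be the span of the monomials $f_{i_1}^{a_1}\cdots f_{i_m}^{a_m}$ with $a_k\geq 0$. Let $\Lambda(\bi)$ be the set of modules with a filtration
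\[
M=M_0\supset M_1\supset\dots\supset M_m=0
\]
in which $M_{k-1}/M_k$ is a sum of copies of $S_{i_k}$, possibly zero. This set is stable under taking submodules. It is closed in each $\Lambda_\nu$, because flag varieties are complete.

\begin{lemma}\label{span}
{\rm(a)} $\bU(\bi)$ is spanned by the $b_Z$ with $Z\subset\Lambda(\bi)$.

{\rm(b)} $\bU f_i^n$ is spanned by the $b_Z$ with $\varepsilon_i^*(Z)\ge n$.
\end{lemma}

\begin{proof}
By Lemma \ref{prod}(a), each space is contained in the asserted span. We prove the reverse inclusions.

Let $M^{(i)}$ be the common kernel of the maps $M\to S_i$. We use the following standard fact (\cite[\S12]{Lus}, \cite[\S5.2]{KSa}). If $Z$ is a component of $\Lambda_\nu$ with $\varepsilon_i(Z)=a$, then there is a component $Z'$ of $\Lambda_{\nu-a\alpha_i}$ with $\varepsilon_i(Z')=0$ such that
\[
Z^\circ=\{M\in\Lambda_\nu:\varepsilon_i(M)=a,\ M^{(i)}\in Z'\}
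\]
is a dense subset of $Z$.

The element $f_i^a$ is a nonzero function on the point $E_{a\alpha_i}$, so it is definite. By Lemma \ref{prod}(a), any $M\in\SSp(f_i^ab_{Z'})$ has a submodule $N\in Z'$ with quotient $S_i^{\oplus a}$. So $\varepsilon_i(M)\ge a$. If equality holds, then $N=M^{(i)}$ and $M\in Z^\circ$. Conversely, for $M\in Z^\circ$ the only such submodule is $M^{(i)}$, so $M\in\SSp(f_i^ab_{Z'})$ by Lemma \ref{prod}(b). Therefore
\begin{equation}\label{tri}
f_i^ab_{Z'}=c\,b_Z+\sum_{\varepsilon_i(Z'')>a}c_{Z''}\,b_{Z''},\qquad c\ne0 .
\end{equation}

For (a), we use induction on $m$, the case $m=0$ being clear. For fixed $m$ and $\nu$, we use descending induction on $a=\varepsilon_i(Z)$, where $i=i_1$. Let $Z\subset\Lambda(\bi)$. For generic $N\in Z'$, the module $M=N\oplus S_i^{\oplus a}$ lies in $Z^\circ$, so it has a filtration of type $\bi$. Then $N=M^{(i)}\subset M_1$, so $N\in\Lambda(i_2,\dots,i_m)$. Hence $Z'\subset\Lambda(i_2,\dots,i_m)$.

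By induction on $m$, the left side of \eqref{tri} lies in $\bU(\bi)$. Thus every $Z''$ occurring on the right lies in $\Lambda(\bi)$, and $b_{Z''}\in\bU(\bi)$ by descending induction. So $b_Z\in\bU(\bi)$.

For (b), interchange submodules and quotients in the proof of \eqref{tri}. With $a=\varepsilon_i^*(Z)$, this gives a component $Z'$ such that $b_{Z'}f_i^a$ is a nonzero multiple of $b_Z$ plus terms with $\varepsilon_i^*>a$. Descending induction on $a$ proves (b).
\end{proof}

For dominant $\lambda$, put $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. Let $\Lambda^\lambda$ be the set of modules with $\varepsilon_i^*(M)\le\lambda_i$ for all $i$. It is stable under taking submodules, and $\Lambda^\lambda_\nu=\Lambda^\lambda\cap\Lambda_\nu$ is open in $\Lambda_\nu$.

\begin{corollary}\label{dem}
{\rm(a)} The vectors $b_Zv_\lambda$, for $Z$ meeting $\Lambda^\lambda_\nu$, form a basis of $V(\lambda)_{\lambda-\nu}$.

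{\rm(b)} Let $w=s_{i_1}\cdots s_{i_m}$ be reduced, and let $u\in\bU_\nu$. Then $uv_\lambda\in V_w(\lambda)$ if and only if $\SSp(u)\cap\Lambda^\lambda\subset\Lambda(i_1,\dots,i_m)$.
\end{corollary}

\begin{proof}
The kernel of $u\mapsto uv_\lambda$ is $J=\sum_i\bU f_i^{\lambda_i+1}$. By Lemma \ref{span}(b), it is spanned by the $b_Z$ with $Z\cap\Lambda^\lambda=\emptyset$. This proves (a).

Put $\bi=(i_1,\dots,i_m)$. The standard recursion $V_{s_iv}(\lambda)=\C[f_i]V_v(\lambda)$, valid for $s_iv>v$, gives $V_w(\lambda)=\bU(\bi)v_\lambda$. By Lemma \ref{span}, $u\in\bU(\bi)+J$ if and only if each component of $\SSp(u)$ lies in $\Lambda(\bi)$ or misses $\Lambda^\lambda$. Since $\Lambda^\lambda$ is open and $\Lambda(\bi)$ is closed, this is the condition in (b).
\end{proof}

\section{Root vectors have full support}\label{sroot}

\begin{proposition}\label{full}
For every positive root $\beta$, the function $f_\beta$ is definite and $\SSp(f_\beta)=\Lambda_\beta$. That is, up to a nonzero scalar,
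\[
f_\beta=\sum_Zm_Z\,b_Z\quad\text{with $m_Z>0$ for every component $Z$ of $\Lambda_\beta$.}
\]
\end{proposition}

We identify the family in (C3) with a family of fibres of the moment map. The analysis of these fibres follows Crawley-Boevey \cite{CB}. The hypersurface that appears was studied by Buchweitz and Mond \cite{BM}.

\begin{proof}
We may assume that $\beta$ is not simple. Let $H$ be the quotient of $\GL_\beta$ by the scalars. It acts simply transitively on the open orbit $O_\beta$. So $O_\beta$ is affine, and $\dim H=\dim E_\beta$; call this number $d$. The complement of an affine open subset of $E_\beta$ has pure codimension one. Let $h_1,\dots,h_m$ be irreducible equations of the components of $E_\beta\setminus O_\beta$. Since $H$ is connected, there are characters $\theta_k$ of $H$ with $h_k(g\cdot y)=\theta_k(g)h_k(y)$.

Every character of $H$ gives a unit on $O_\beta\cong H$, and every unit on $O_\beta$ is a constant times a Laurent monomial in the $h_k$. So the $\theta_k$ generate the character group of $H$. We write characters additively and identify them with their differentials. For $\theta=\prod_i\det_i^{c_i}$, put $\theta\cdot\nu=\sum_ic_i\nu_i$. The characters of $H$ are the characters of $\GL_\beta$ with $\theta\cdot\beta=0$.

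The root $\beta$ is indivisible, so no dimension vector $\nu$ with $0<\nu<\beta$ is proportional to it. For each of these finitely many $\nu$, some $\theta_k\cdot\nu$ is therefore nonzero. Hence we can choose positive integers $a_k$ such that $\theta=\sum a_k\theta_k$ satisfies
\begin{equation}\label{generic}
\theta\cdot\nu\ne0\qquad\text{for all }0<\nu<\beta .
\end{equation}
Put $h=\prod h_k^{a_k}$, so that $O_\beta=\{h\ne0\}$. The moment map takes values in $(\operatorname{Lie}H)^*$. Consider
\[
\mathcal X'=\{(y,\eta,t)\in T^*E_\beta\times\C:\ \mu(y,\eta)=t\theta\}.
\]

Let $(y,\eta,t)\in\mathcal X'$ with $t\ne0$. Suppose that $y$ has a direct summand of dimension $\nu$, with $0<\nu<\beta$. The projection $\xi$ onto that summand satisfies $\xi\cdot y=0$. Then $0=\langle\mu(y,\eta),\xi\rangle=t\,\theta\cdot\nu$, contradicting \eqref{generic}. Hence $y\in O_\beta$. At such a point $\operatorname{Lie}H\to E_\beta$, $\xi\mapsto\xi\cdot y$, is bijective. So the equation $\mu(y,\eta)=t\theta$ has the unique solution $\eta=t\,dh(y)/h(y)$. Thus $\mathcal X'\cap\{t\ne0\}$ is exactly the set displayed in (C3).

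Now $\mathcal X'$ is defined by $d$ equations in a space of dimension $2d+1$, so each of its components has dimension at least $d+1$. Its fibre at $t=0$ is $\Lambda_\beta$, which has dimension $d$. So no component of $\mathcal X'$ lies in that fibre, and $\mathcal X'$ is the closure $\mathcal X$ of (C3). By (C3), $1_{O_\beta}$ is definite and $\SSp(1_{O_\beta})=\Lambda_\beta$.
\end{proof}

\section{Proofs of Theorems \ref{C} and \ref{A}}\label{sproof}

\begin{proof}[Proof of Theorem \ref{C}]
Put $\nu=\lambda-x\lambda$. The weight $x\lambda$ has multiplicity one. By Corollary \ref{dem}(a), exactly one component $Z$ of $\Lambda_\nu$ meets $\Lambda^\lambda$. So $\Lambda_\nu^\lambda\subset Z$, and we may take $v_{x\lambda}=b_Zv_\lambda$.

We claim that a module $M\in\Lambda^\lambda$ has at most one submodule of dimension $\nu$. Let $N_1,N_2$ be such submodules. Then $N_1\cap N_2$ and $N_1+N_2$ lie in $\Lambda^\lambda$, and they have dimensions $\nu-\kappa$ and $\nu+\kappa$ for some $\kappa$. By Corollary \ref{dem}(a), both $x\lambda+\kappa$ and $x\lambda-\kappa$ are weights of $V(\lambda)$. Since $x\lambda$ is a vertex of the weight polytope, $\kappa=0$. So $N_1=N_2$.

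Let $D$ be the set of $M\in\Lambda^\lambda_{\nu+\beta}$ having a submodule of dimension $\nu$. Lemma \ref{prod}(a) gives
\[
\SSp(ub_Z)\cap\Lambda^\lambda\subset D\qquad\text{for all }u\in\bU_\beta .
\]
Now let $M\in D$, and let $N$ be its unique submodule of dimension $\nu$. Then $N\in\Lambda^\lambda_\nu\subset\SSp(b_Z)$. By Proposition \ref{full}, $M/N\in\Lambda_\beta=\SSp(f_\beta)$. Both $f_\beta$ and $b_Z$ are definite, so $M\in\SSp(f_\beta b_Z)$ by Lemma \ref{prod}(b). We have shown that
\[
\SSp(ub_Z)\cap\Lambda^\lambda\ \subset\ \SSp(f_\beta b_Z)\cap\Lambda^\lambda\qquad\text{for all }u\in\bU_\beta .
\]
The theorem follows from Corollary \ref{dem}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{easy}, it remains to prove (1)$\Rightarrow$(2). Suppose that $\beta=\gamma_j$ is a weight of $T_xX^w$, and let $h\in I_\beta$. Using the projection in \eqref{chart}, extend $h$ to a regular function on $\Omega_x$ which vanishes on $X^w\cap\Omega_x$.

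Let $\rho$ be the sum of the fundamental weights. The chart $\Omega_x$ is the nonvanishing locus of the Pl\"ucker coordinate $p\in V(\rho)^*$ of weight $-x\rho$. For large $m$, the section $hp^m$ extends to $G/B$. By the Borel--Weil theorem it is given by a linear form $\phi\in V(\lambda)^*$, where $\lambda=m\rho$. It vanishes on a dense subset of $X^w$. So $\phi$ kills the linear span of the cone over $X^w$, which is $V^w(\lambda)=U(\fn^-)v_{w\lambda}$.

Since $X^w\subset\mathbb P(V^w(\lambda))$ and $\beta$ is a tangent weight, we have $e_\beta v_{x\lambda}\in V^w(\lambda)$. (This is the easy direction of Polo's criterion.) Apply Theorem \ref{C} to $w_0x$, $w_0w$ and $-w_0\beta$, and translate by $w_0$. We obtain $U(\fn)_\beta\,v_{x\lambda}\subset V^w(\lambda)$. Thus $\phi$ kills $U(\fn)_\beta\,v_{x\lambda}$.

Normalize $v_{x\lambda}$ so that $p^m(v_{x\lambda})=1$. For $\xi=\sum_{\alpha>0}c_\alpha e_\alpha$ we have $p^m(\exp(\xi)v_{x\lambda})=1$, and so
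\[
h(\exp(\xi)xB)=\sum_{k\ge0}\frac{\phi(\xi^kv_{x\lambda})}{k!}.
\]
Give $c_\alpha$ degree $\alpha$. The left side is homogeneous of degree $\beta$. On the right, the coefficient of each monomial of degree $\beta$ lies in $\phi(U(\fn)_\beta\,v_{x\lambda})=0$. Hence $h$ vanishes on $\exp(\fn)xB=C_x$, so $h=0$.
\end{proof}

\section{Folding}\label{sfold}

Now let $G$ be arbitrary. We show that $Y_x^w$ is a scheme-theoretic linear section of the corresponding variety for $\widetilde G$. We use the lifting property of Bruhat order in the following form: for a simple reflection $s$ and a word $\mathbf a$,
\begin{equation}\label{lift}
(s,\mathbf a)\text{ contains }w\iff\mathbf a\text{ contains }\min(w,sw).
\end{equation}
The symmetric statement holds for $(\mathbf a,s)$.

The next result is due to Knutson \cite{Knu}. We include a short proof.

\begin{proposition}\label{grob}
For the lexicographic order with $z_1>\dots>z_l$, the initial ideal of $I$ is spanned by the monomials that are not face monomials.
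\end{proposition}

\begin{proof}
By Lemma \ref{hilb}, it suffices to show that a polynomial $h$ whose leading monomial is a face monomial does not vanish identically on $Y_x^w$. We use induction on $l$, the case $l=0$ being clear. Put $i=i_1$ and $x'=s_ix$. Write points of $C_x$ as $u_i(z_1)\dot s_iy$ with $y\in C_{x'}$. Write $h=z_1^dg+(\text{terms of lower degree in }z_1)$, with $0\neq g\in\C[z_2,\dots,z_l]$.

Suppose that $d>0$. Then the leading monomial of $g$ is a face monomial for $x'$ and $w$. By induction, $g(y_0)\ne0$ for some $y_0\in Y_{x'}^w$. A calculation in $\mathrm{SL}_2$ shows that $u_i(z)\dot s_iu_i(1/z)\in B^-$ for $z\ne0$. So the point with $z_1=z$ and $y=u_i(1/z)y_0$ lies in $Y_x^w$. As $z\to\infty$, the value of $z^{-d}h$ at this point tends to $g(y_0)\ne0$.

Suppose that $d=0$, and put $w'=\min(w,s_iw)$. By \eqref{lift} and induction, $g(y)\ne0$ for some $y\in Y_{x'}^{w'}$. By density we may take $y\in B^-w'B/B$. It suffices to find $z$ with $u_i(z)\dot s_iy\in X^w$. Let
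\[
P=B^-\sqcup B^-\dot s_iB^-=B^-\sqcup B^-u_i(\C)\dot s_i
\]
be the minimal parabolic subgroup. If $w'=w$, then $X^w$ is $P$-stable and any $z$ works. If $w'=s_iw$, then some element of $\dot s_iB^-$ carries $y$ to $wB$. It lies in $B^-u_i(z)\dot s_i$ for some $z$, and this $z$ works.
\end{proof}

Use tildes for the objects attached to $\widetilde G$, $\tilde\bs$ and $w$. Index the positions of $\tilde\bs$ by pairs $(k,a)$, where $a$ runs over the $\sigma$-orbit of nodes corresponding to $i_k$. Each simple root $\mathrm{SL}_2$ of $G$ is embedded diagonally in the product of the commuting root $\mathrm{SL}_2$'s of its orbit. So in the coordinates \eqref{coords}, the inclusion $C_x\subset\widetilde C_x$ corresponds to the surjection
\[
\pi:\widetilde R\to R,\qquad z_{k,a}\mapsto z_k .
\]
The automorphism $\sigma$ permutes the variables of each block transitively. It preserves $\widetilde I$ because it fixes $w$ and $x$. It also preserves the set of faces for $\tilde\bs$, because the letters in a block commute.

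\begin{lemma}\label{trans}
If $F\subset[l]$ is not a face for $\bs$, then there is a nonface $\widetilde F$ for $\tilde\bs$ consisting of exactly one position from each block $k\in F$.
\end{lemma}

\begin{proof}
Let $v\in W$. If $s_iv<v$, then all letters of the block of $s_i$ are left descents of $v$ in $\widetilde W$. Otherwise none of them is. These letters commute, so the operation $v\mapsto\min(v,s_iv)$ is the composite of the corresponding operations for the letters of the block. By \eqref{lift}, a word in $W$ contains $w$ if and only if its unfolding does. Thus deleting all the blocks $k\in F$ from $\tilde\bs$ leaves a word that does not contain $w$.

We now treat these blocks one at a time, restoring all but one letter of each. Suppose that the current word $(\mathbf a,\mathbf b)$ does not contain $w$, and that the next block to be treated belongs between $\mathbf a$ and $\mathbf b$. By \eqref{lift} and its symmetric form, there is $w'\in\widetilde W$ such that, for every word $\mathbf c$,
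\[
(\mathbf a,\mathbf c,\mathbf b)\text{ contains }w\iff\mathbf c\text{ contains }w' .
\]
Taking $\mathbf c$ empty shows that $w'\ne e$. Choose a simple reflection $s\le w'$. The letters of the block are distinct, so we can remove one of them to get a word $\mathbf c$ in which $s$ does not occur. Then $(\mathbf a,\mathbf c,\mathbf b)$ does not contain $w$.
\end{proof}

\begin{proposition}\label{section}
We have $\pi(\widetilde I)=I$. That is, $Y_x^w=\widetilde Y_x^w\cap C_x$ as schemes.
\end{proposition}

\begin{proof}
Since $X^w\subset\widetilde X^w$, the ideal $\pi(\widetilde I)$ is contained in $I$. It is homogeneous.

For a nonface $H$ of $\tilde\bs$, let $z^H$ be the product of the variables indexed by $H$. By Proposition \ref{grob}, the face monomials form a basis of $\widetilde R/\widetilde I$. So there is a unique element
\[
g_H=z^H-(\text{a linear combination of face monomials})\in\widetilde I,
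\]
and its lexicographic leading monomial is $z^H$. Uniqueness gives $\sigma(g_H)=g_{\sigma H}$.

There are finitely many $H$. We can therefore assign positive real weights $\omega$ to the variables so that, for every $H$, the monomial $z^H$ has strictly larger weight than all other monomials of $g_H$. Since $\sigma$ permutes the $g_H$, each $\sigma^n\omega$ has the same property. So does their average $\bar\omega$. This average is constant on blocks, so it defines weights on the variables of $R$, and $\pi$ preserves the weights of monomials. Choose a monomial order on $R$ refining these weights.

Let $F$ be a nonface for $\bs$, and take $\widetilde F$ as in Lemma \ref{trans}. Then $\pi(g_{\widetilde F})$ has leading monomial $\prod_{k\in F}z_k$. Hence the initial ideal of $\pi(\widetilde I)$ contains every monomial that is not a face monomial. By Lemma \ref{hilb},
\[
\dim\bigl(R/\pi(\widetilde I)\bigr)_\nu\le\dim(R/I)_\nu\qquad\text{for all }\nu .
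\]
Together with $\pi(\widetilde I)\subset I$, this proves equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{section}, $T_xY_x^w=T_x\widetilde Y_x^w\cap T_xC_x$. The line of weight $\gamma_j$ in $T_xC_x$ is spanned by $\sum_a\partial/\partial z_{j,a}$. The space $T_x\widetilde Y_x^w$ is spanned by coordinate vectors, since their $\widetilde T$-weights are distinct, and it is $\sigma$-stable. So it contains this sum if and only if it contains any one of the summands. Now apply Theorem \ref{A} to $\widetilde G$.
\end{proof}

\section{Examples}

\begin{example}
Let $G$ be simply laced and let $x=s_\beta$ be a reflection. Choose a palindromic reduced word $\bs$ for $x$, of length $2m+1$. Then $\gamma_{m+1}=\beta$. Every other inversion satisfies $\langle\gamma_k,\beta^\vee\rangle=1$ and $\gamma_{2m+2-k}=-s_\beta\gamma_k=\beta-\gamma_k$. Pairing with $\beta^\vee$ shows that these $m$ pairs give all the nontrivial decompositions of $\beta$.

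Hence $\beta$ is a weight of $T_xX^w$ if and only if $\bs$ still contains $w$ after deleting the middle letter, and also after deleting any one symmetric pair of letters. For the highest root of $E_8$, this amounts to $29$ subword tests on a word of length $57$.

For the highest root of $D_4$, with central node $2$, take
\[
\bs=(s_2,s_1,s_3,s_4,s_2,s_4,s_3,s_1,s_2).
\]
Deleting the pairs of letters $s_1$, $s_3$, $s_4$ in turn shows that $w$ can involve none of them. So $\beta$ is a tangent weight exactly when $w\in\{e,s_2\}$. It is a curve weight only when $w=e$, while the test that deletes the middle letter alone is passed by every $w\le s_2s_1s_3s_4s_2$. The answer lies strictly between these two conditions.
\end{example}

\begin{example}\label{C4}
The implication (1)$\Rightarrow$(2) fails in type $C_4$. After translating by $w_0$, consider $X_v=\overline{BvB/B}$ at the point $eB$, where
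\[
v=s_1s_2s_3s_4s_3s_2s_1=s_\beta,\qquad\beta=2\alpha_1+2\alpha_2+2\alpha_3+\alpha_4 .
\]
The $T$-stable curve from $eB$ to $vB$ shows that $-\beta$ is a tangent weight. The element $u=s_2s_1s_3s_2$ is minimal in its coset modulo the stabilizer of the fundamental weight $\omega_2$, and $u\not\le v$. So the Pl\"ucker coordinate dual to $v_{u\omega_2}$ vanishes on $X_v$. On $B^-B/B$ it gives a nonzero equation of weight $\omega_2-u\omega_2=\alpha_1+2\alpha_2+\alpha_3$. Multiplying by coordinates of weights $\alpha_1,\alpha_3,\alpha_4$ gives a nonzero equation of weight $\beta$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BL} S. Billey and V. Lakshmibai, \emph{Singular loci of Schubert varieties}, Progr. Math. 182, Birkh\"auser, 2000.

\bibitem{BM} R.-O. Buchweitz and D. Mond, Linear free divisors and quiver representations, in \emph{Singularities and computer algebra}, London Math. Soc. Lecture Note Ser. 324, 2006.

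\bibitem{Car} J. B. Carrell, The Bruhat graph of a Coxeter group, a conjecture of Deodhar, and rational smoothness of Schubert varieties, Proc. Sympos. Pure Math. 56, Part 1 (1994).

\bibitem{CB} W. Crawley-Boevey, Geometry of the moment map for representations of quivers, Compositio Math. 126 (2001).

\bibitem{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{Gin} V. Ginsburg, Characteristic varieties and vanishing cycles, Invent. Math. 84 (1986).

\bibitem{GK1} W. Graham and V. Kreiman, Equivariant $K$-theory and tangent spaces to Schubert varieties, arXiv:2002.02076.

\bibitem{GK2} W. Graham and V. Kreiman, Tangent spaces and $T$-invariant curves of Schubert varieties, arXiv:2202.11022.

\bibitem{Hen} L. Hennecart, Geometric realisations of the unipotent enveloping algebra of a quiver, arXiv:2209.06552.

\bibitem{KSa} M. Kashiwara and Y. Saito, Geometric construction of crystal bases, Duke Math. J. 89 (1997).

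\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{Knu} A. Knutson, Frobenius splitting, point-counting, and degeneration, arXiv:0911.4941.

\bibitem{KM} A. Knutson and E. Miller, Subword complexes in Coxeter groups, Adv. Math. 184 (2004).

\bibitem{Lak} V. Lakshmibai, Tangent spaces to Schubert varieties, Math. Res. Lett. 2 (1995); On tangent spaces to Schubert varieties, J. Algebra 230 (2000); part II, J. Algebra 224 (2000).

\bibitem{LS} V. Lakshmibai and C. S. Seshadri, Singular locus of a Schubert variety, Bull. Amer. Math. Soc. 11 (1984).

\bibitem{Lus} G. Lusztig, Quivers, perverse sheaves, and quantized enveloping algebras, J. Amer. Math. Soc. 4 (1991).

\bibitem{Polo} P. Polo, On Zariski tangent spaces of Schubert varieties, and a proof of a conjecture of Deodhar, Indag. Math. 5 (1994).

\bibitem{Rie} C. Riedtmann, Lie algebras generated by indecomposables, J. Algebra 170 (1994).

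\bibitem{Sav} A. Savage, Quiver varieties and Demazure modules, Math. Ann. 335 (2006).

\bibitem{ST} A. Savage and P. Tingley, Quiver grassmannians, quiver varieties and the preprojective algebra, Pacific J. Math. 251 (2011).

\bibitem{Wil} M. Willems, $K$-th\'eorie \'equivariante des tours de Bott. Application \`a la structure multiplicative de la $K$-th\'eorie \'equivariante des vari\'et\'es de drapeaux, Duke Math. J. 132 (2006).

\end{thebibliography}

\end{document}
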